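\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title[Large grids in extremal incidence configurations]{Large grids in extremal incidence configurations, and Erd\H{o}s's unit circle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

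\begin{abstract}
We prove that, for any $n$ points in $\R^2$, only $o(n^2)$ unit circles contain three or more of the points. This was conjectured by Erd\H{o}s. The proof rests on a structure theorem for extremal configurations at the endpoint of the Szemer\'edi-Trotter bound: if $n$ lines, $n$ unit circles, or $n$ algebraic curves of bounded degree crossing at angles $\gtrsim 1$ have $\gtrsim n^2$ triple points, then they contain large triangular grids. We then show that unit circles cannot form such grids.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our subject is arrangements of plane curves with quadratically many triple points. If $P\subset\R^2$ is finite, and $\mathcal C$ is a finite family of lines or of unit circles, then the number of incidences satisfies
\begin{equation}\label{st}
|\mathcal I(P,\mathcal C)|\lesssim |P|^{2/3}|\mathcal C|^{2/3}+|P|+|\mathcal C|,
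\end{equation}
see \cite{ST,SST}. Orponen and Yi \cite{OY} found large cliques in all near-extremal configurations for a $\delta$-discretised relative of \eqref{st}. They single out the structure of the extremisers of \eqref{st} itself as an open problem, and observe that cliques cannot be the answer there.

We address this problem in the endpoint range $|P|\sim|\mathcal C|^2$. Generic arrangements have quadratically many double points, so the problem begins with triple points. The following object takes the place of a clique.

\begin{definition}[$T$-grid]
A \emph{marked family} is a set $H$ of triples of distinct curves, where each triple comes with a point common to its three curves, and different triples have different points. A \emph{$T$-grid} in $H$ consists of distinct curves $p_1,\dots,p_T$, $q_1,\dots,q_T$, $r_2,\dots,r_{2T}$ such that $\{p_i,q_j,r_{i+j}\}\in H$ for all $1\le i,j\le T$.
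\end{definition}

\begin{thm}\label{main}
For all $c>0$ and $D,T\ge1$ there exists $n_0$ such that the following holds for $n\ge n_0$. Let $H$ be a marked family of at least $cn^2$ triples, formed from $n$ irreducible real algebraic curves of degree at most $D$. Assume one of the following:
\begin{itemize}
\item[(a)] the curves are lines;
\item[(b)] at every marked point, the three curves are smooth and make angles $\ge c$;
\item[(c)] the curves are unit circles.
\end{itemize}
Then $H$ contains a $T$-grid.
\end{thm}

Lines form grids of every size. Unit circles do not:

\begin{proposition}\label{nogrid}
There exists $T_0$ such that no marked family of unit circles in $\R^2$ contains a $T_0$-grid.
\end{proposition}

A unit circle passes through three given points exactly when its centre lies on the three unit circles around them. Theorem \ref{main}(c) and Proposition \ref{nogrid} therefore give our main application.

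\begin{cor}\label{erdos}
Any $n$ unit circles in $\R^2$ have $o(n^2)$ points lying on three or more of them. Equivalently, for any $n$ points in $\R^2$, only $o(n^2)$ unit circles contain three or more of the points.
\end{cor}

\begin{remark}\label{hyp}
Corollary \ref{erdos} fails for translates of the hyperbola $zw=1$, and hence for complex unit circles. Consider the translates with centres $(2t/(t^2-1),t)$. The three which pass through $(z,w)$ correspond to the roots of
\[ zt^3-(1+zw)t^2+(2w-z)t-(1-zw)=0, \]
and these roots satisfy $\sum_i 1/(t_i^2-1)=-1$. Letting $1/(t^2-1)$ run through three suitable arithmetic progressions gives $\gtrsim n^2$ triple points. This example will reappear in the proof of Proposition \ref{nogrid}.
\end{remark}

\subsection{Related work and further problems}
Erd\H{o}s \cite{Er} asked how many unit circles can contain three of $n$ given points, and conjectured the bound $o(n^2)$; see also \cite{BMP}. Counting pairs gives $n(n-1)/3$, and we know of no earlier subquadratic bound. Elekes \cite{El} constructed examples with $\gtrsim n^{3/2}$ circles.

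The closest earlier results assume that the curves come from three one-parameter families. In that setting, Elekes and Szab\'o \cite{ES12} showed that quadratically many triple points come from a group. Elekes, Simonovits and Szab\'o \cite{ESS} deduced a subquadratic bound for unit circles through three fixed points, and Raz, Sharir and Solymosi \cite{RSS} improved it to $O(n^{11/6})$. In Theorem \ref{main} no such families are given. For lines, triangular grids and their relation to cubic curves are central in \cite{ES13} and in Green and Tao's work \cite{GT} on sets with few ordinary lines.

Several ideas below have known sources. The passage to dense pieces of bounded size goes back to Solymosi \cite{So}. Treating collinear triples as a locally correctable linear system is the viewpoint of \cite{BDWY}. Our auxiliary polynomial is in the spirit of the inverse sieve \cite{HV,Wa}. The use of ramification in Proposition \ref{nogrid} is related to the envelope argument of \cite{ESS}.

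The proof gives no explicit rate in Corollary \ref{erdos}, and we do not know whether a power can be saved. A power saving in \eqref{st} for unit circles, in the range $|P|\sim|\mathcal C|$, has been announced in \cite{OAI}. We say nothing here about the extremisers of \eqref{st} in that range.

\subsection{Outline of the paper}
We argue by contradiction, starting from a sequence of dense configurations without $T$-grids. Section \ref{s2} collects the tools. Section \ref{s3} shows that such configurations can degenerate only in very limited ways modulo a valuation. Section \ref{s4} uses the topology of $\R^2$ to construct a local limit of a line arrangement, in which a bounded piece generates everything. In Section \ref{s5} these facts are combined with the product formula to prove Theorem \ref{main}(a). Section \ref{s6} reduces cases (b) and (c) to case (a), and Section \ref{s7} proves Proposition \ref{nogrid}.

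\section{Preliminaries}\label{s2}

\subsection{Notation and wild sequences}
A \emph{system} is a finite set $H\subset P_1\times P_2\times P_3$ of \emph{triples}, any two of which share at most one \emph{vertex}. The disjoint sets $P_i$ are the \emph{colours}. We keep only vertices which occur in some triple, and write $n_i=|P_i|$ and $n=n_1+n_2+n_3$. A typical triple is $e=(p,q,r)$. By B\'ezout's theorem and a random colouring, a marked family as in Theorem \ref{main} contains a system with $\gtrsim n^2$ triples.

Fix $T$. A sequence of systems is \emph{wild} if $n\to\infty$, $|H|\gtrsim n^2$, and no member contains a $T$-grid. We suppress the index of the sequence; implicit constants do not depend on it. A \emph{large part} is a sequence of subsystems $H'\subset H$, along a subsequence, with $|H'|\gtrsim|H|$. Large parts of wild sequences are wild. By \emph{pruning}, that is, repeatedly deleting vertices of small degree, we obtain a large part with all degrees $\gtrsim n$.

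\begin{lemma}\label{pig}
\emph{(a)} Partition a system $H$ into cells. If the cell of $(p,q,r)$ is determined by $p$, and also by $q$, then some cell has at least $|H|^2/n^2$ triples.

\emph{(b)} Let $b$ map the vertices of a wild sequence to linearly ordered sets. Then there are a value $z$ and a large part on which $z$ lies weakly between $b(p)$ and $b(q)$.
\end{lemma}

\begin{proof}
(a) If the cell $H_i$ uses $a_i$ vertices of $P_1$ and $b_i$ of $P_2$, then $\sum|H_i|^{1/2}\le\sum(a_ib_i)^{1/2}\le n$. (b) Order the vertices by $b$ and split them into $m$ equal intervals. Only $O(n^2/m)$ triples have $p,q$ in the same interval.
\end{proof}

\subsection{Incidence bounds}
The following results hold over $\C$, hence over all fields of characteristic zero.
\begin{itemize}
\item[(I1)] The bound \eqref{st} holds for lines \cite{To,Za}.
\item[(I2)] Any $N$ points and $N$ irreducible plane curves of degree $\le D$ have $o_D(N^{3/2})$ incidences \cite{SSZ}.
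\item[(I3)] Let $S_i$, $i=1,2,3$, be sets of at most $n$ points on irreducible plane curves $C_i$ of degree $\le D$. Then $S_1\times S_2\times S_3$ contains $O_D(n^{11/6})$ collinear triples of distinct points, unless $C_1\cup C_2\cup C_3$ is a line or a cubic \cite[Section 6]{RSZ}.
\item[(I4)] Let $A,B\subset\PP^1$ have at most $n$ points. If $\gtrsim n$ M\"obius maps each send $\gtrsim n$ points of $A$ into $B$, then $\gtrsim n$ of the maps lie on a curve of bounded degree in $\mathrm{PGL}_2$.
\end{itemize}
Over $\R$, (I4) is due to Elekes and Kir\'aly \cite{EK}. Over $\C$, only $O(n)$ maps send $\gtrsim n$ points of $A$ into $A$ by \cite{SoT}, so the given maps have multiplicative energy $\gtrsim n^3$. By \cite{Tao} and Helfgott's theorem for $\mathrm{SL}_2(\C)$ (see \cite[Theorem 2.1]{BGT}), $\gtrsim n$ of them lie in a coset of an abelian subgroup.

\begin{lemma}\label{cut}
Let $H$ be a marked system of $n$ irreducible real curves of bounded degree, with $|H|\gtrsim n^2$. Let $K\le n$ exceed a large constant, and cut each curve into $O(n/K)$ arcs. Then $H$ has a connected subsystem with $O(K)$ vertices and $\gtrsim K^2$ triples, whose marked points lie on a single arc of each curve.
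\end{lemma}

\begin{proof}
By polynomial partitioning \cite{GK}, a polynomial of degree $O(n/K)$ divides the plane into cells containing $O(K^2)$ marked points each. Its zero set contains $O(n^2/K)$ marked points, and refines the given arcs into $O(n^2/K)$ arcs. Repeatedly discard the triples on arcs with fewer than $c'K$ triples. For small $c'$, some cell remains non-empty. It has $O(K)$ surviving arcs and $\gtrsim K^2$ triples. Each curve lies in $O(K)$ of these triples, so it contributes $O(1)$ arcs. Choose one arc of each curve at random, and apply Lemma \ref{pig}(a) to the connected components.
\end{proof}

\subsection{Homomorphisms}
A \emph{homomorphism} is a map $\varphi$ from the vertices to an abelian group such that $\varphi(p)+\varphi(q)+\varphi(r)=0$ on every triple. We only use groups with $O_m(1)$ elements of order at most $m$. The \emph{fibre} $H_\tau$ consists of the triples with $(\varphi(p),\varphi(q),\varphi(r))=\tau$.

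\begin{lemma}\label{hom}
Given homomorphisms on a wild sequence, some sequence of their fibres is wild. In particular, they cannot be injective on each colour.
\end{lemma}

\begin{proof}
Let $w_i(\tau)$ be the sizes of the three level sets defining $H_\tau$. Two entries of $\tau$ determine the third, so $\sum_\tau w_iw_j\le n^2$ for $i\ne j$. Hence a large part consists of fibres with $|H_\tau|\gtrsim\max_{i\neq j} w_iw_j$. Since $|H_\tau|\le\min_{i\neq j} w_iw_j$, these satisfy $w_i\sim|H_\tau|^{1/2}$. If their sizes are unbounded, we are done.

Otherwise $\varphi$ is injective on each colour of a large part. Apply the Balog-Szemer\'edi-Gowers and Green-Ruzsa theorems \cite{TV}. After passing to a large part and translating, $\varphi(P_1)$ and $\varphi(P_2)$ lie in a symmetric coset progression $Q$ of rank $O(1)$ and size $O(n)$. Fix $N$. For large $n$ there is $d$ of order $>2N$ with $d,2d,\dots,Nd\in Q$. Averaging over $a,b\in Q+Q$, we find $a,b$ such that $(a+id,b+jd)$ comes from a triple for $\gtrsim N^2$ pairs $1\le i,j\le N$, with a constant independent of $N$. For large $N$, the multidimensional Szemer\'edi theorem \cite{FK} yields a $T$-grid.
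\end{proof}

\section{Shadows}\label{s3}

In this section all fields, including residue fields, have characteristic zero. Valuations are written multiplicatively and may have any rank.

\begin{definition}
A \emph{drawing} of $H$ over $k$ is an injective map from the vertices to $\PP^2(k)$ which places the triples on pairwise distinct lines.

Let $x$ map the vertices to $\PP^1(k)$, injectively on each triple, and choose lifts $\tilde x(p)\in k^2$. Each triple has a relation $\alpha\tilde x(p)+\beta\tilde x(q)+\gamma\tilde x(r)=0$ with $\alpha\beta\gamma\ne0$. A \emph{solution} is a $k$-valued function on the vertices which satisfies these relations. We call $x$ a \emph{shadow} if, on every subsystem with at least two triples, the space of solutions has dimension at least $3$. Its \emph{type} is the number of colours on which it is constant.
\end{definition}

If $x$ takes finite values, we use $\tilde x=(x,1)$. Then $y$ is a solution exactly when $(x,y)$ maps every triple into a line. Thus a generic projection of a drawing is a shadow. By duality, Theorem \ref{main}(a) says that no wild sequence has real drawings.

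\subsection{From shadows to drawings}
Put $\Phi(H)=|H|/(n_1n_2n_3)^{2/3}$. Since $|H|\le n_in_j$ for $i\neq j$, we have $\Phi^3\le\min n_i/\max n_i$. Deleting a vertex of $P_i$ of degree $<|H|/(2n_i)$ decreases neither $\Phi$ nor $|H|/(n_1n_2n_3)^{1/2}$. So we can pass to a large part, without decreasing $\Phi$, in which all degrees are at least $\kappa n$. Here $\kappa>0$ depends only on a lower bound for $\Phi$. Then
\begin{equation}\label{supp}
\text{every non-zero solution is non-zero on at least $\kappa n$ vertices.}
\end{equation}

\begin{lemma}\label{type3}
No wild sequence has shadows of type $3$.
\end{lemma}

\begin{proof}
Otherwise choose one for which $\lim\Phi$ is very close to its supremum over all such sequences, and for which \eqref{supp} holds. After rescaling the lifts, the solutions are the homomorphisms to $k$. Take one which is not constant on every colour, and let $f_1,f_2,f_3$ be its distributions on the colours. On $\{\tau\in k^3:\tau_1+\tau_2+\tau_3=0\}$ define probability measures $\mu_{ij}(\tau)=f_i(\tau_i)f_j(\tau_j)$. We claim that
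\begin{equation}\label{young}
\sum_\tau\big(f_1(\tau_1)f_2(\tau_2)f_3(\tau_3)\big)^{2/3}=\sum_\tau(\mu_{12}\mu_{13}\mu_{23})^{1/3}\le1-c,\qquad c=c(\kappa)>0.
\end{equation}
(This is a form of the strict Young inequality, compare \cite{Fo}.) If the sum is close to $1$, the three measures are close in total variation. Order the group $(k,+)$, sample $\tau,\tau'$ independently, and let $s_i$ be the sign of $\tau_i-\tau_i'$. Under $\mu_{ij}$ the product $s_is_j$ has mean zero. But $s_1s_2+s_1s_3+s_2s_3=-1$ whenever $\tau\ne\tau'$. So the measures have a common atom of mass close to $1$. Subtracting this atom from the solution contradicts \eqref{supp}.

By \eqref{young}, the fibres with $\Phi(H_\tau)\ge(1+c/2)\Phi(H)$ form a large part. By Lemma \ref{hom}, some sequence of them is wild. This contradicts the choice of $H$.
\end{proof}

\begin{lemma}\label{draw}
Let $x$ be finite-valued shadows of a wild sequence. Then a large part has drawings of the form $(x,y)$, over the same fields.
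\end{lemma}

\begin{proof}
Pass to a large part in which different colours have disjoint sets of $x$-values, and each colour is either constant or \emph{diffuse}, meaning that each value occurs in $o(n^2)$ triples. By Lemma \ref{type3}, some colour is diffuse, say $P_3$. Pass to a further large part which satisfies \eqref{supp}, and for which $\lim\Phi$ is within a factor $1-\epsilon$ of its supremum over large parts. Let $y$ be a solution which is not affine in $x$. The map $(x,y)$ need not be injective. Write $H_\ell$ for the triples which it maps into a line $\ell$.

\emph{Making every line light.} Along a subsequence, let $m_i$ be the limiting proportion of triples on the $i$-th heaviest line. Let $f_1(i),f_2(i),f_3(i)$ be the limiting proportions of the three colours on it. Two lines meet in at most one point, so $\sum_if_1f_2\le1$, and also $\sum_if_3\le1$ because $P_3$ is diffuse. By \eqref{supp}, $f_1f_2f_3\le1-\kappa$. Near-maximality of $\Phi$ and Cauchy-Schwarz give
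\[ (1-\epsilon)\sum_im_i\le\sum_i(f_1f_2f_3)^{2/3}\le(1-\kappa)^{1/6}. \]
For small $\epsilon$ we get $\sum m_i<1$. So, on a large part, $\max_\ell|H_\ell|=o(n^2)$.

\emph{Making the map injective.} Let $W_i(\ell)$ count the vertices of $P_i$ mapped into $\ell$, and let $W(\ell)=\sum_i W_i(\ell)$. We have $\sum_\ell W_iW_j\le n^2$ for $i\neq j$. As in Lemma \ref{hom}, we may keep only lines with $|H_\ell|\sim W(\ell)^2$; then $W(\ell)=o(n)$. For dyadic $W,w$, let there be $\theta_W(n/W)^2$ such lines with $W(\ell)\sim W$, and $\sigma_wn/w$ points with $\sim w$ preimages. Thus $\sum\theta_W+\sum\sigma_w\lesssim1$. Each incidence between these points and lines accounts for $O(wW)$ triples. By (I1), they account in total for
\[ \lesssim n^2\big((\sigma_w\theta_W)^{2/3}(w/W)^{1/3}+\sigma_wW/n+\theta_Ww/W\big) \]
triples. The sum over $w\le W/t$ is $O(t^{-1/3}n^2)+o(n^2)$.

Fix $t$ large. Then a large part uses, on each line $\ell$, only the $O(1)$ points with $\gtrsim W(\ell)$ preimages. Group its triples by their three image points, and keep the groups with $\gtrsim W(\ell)^2$ triples. On each group, $x$ has type $3$. So $W(\ell)=O(1)$ by Lemma \ref{type3}. Finally, choose at random one vertex over each point and one triple on each line.
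\end{proof}

\begin{lemma}\label{curve}
No wild sequence has drawings in which $P_1$ and $P_2$ lie on two lines, or on one irreducible curve of bounded degree. In particular, no wild sequence has shadows of type $\ge2$.
\end{lemma}

\begin{proof}
We work over $\C$. Suppose that a large part has $P_3$ on a curve of bounded degree. By (I3), a large part lies on the smooth locus of a cubic. The group law of the cubic gives an injective homomorphism, contrary to Lemma \ref{hom}. So, after pruning, every curve of bounded degree contains $o(n)$ points of $P_3$.

For two lines or a conic, projection from $r\in P_3$ is a M\"obius map which determines $r$. Then (I4) gives a contradiction.

Let $P_1,P_2\subset C$ with $\deg C\ge3$. Below, ``generic'' means outside a proper subvariety of bounded degree, so all but $o(n^2)$ pairs $(r,r')\in P_3^2$ are generic. Let $\Gamma_r\subset C^2$ be the closure of the set of pairs $p\ne q$ collinear with $r$. It is irreducible for generic $r$, by Bertini's theorem. By Cauchy-Schwarz, $\gtrsim n^2$ pairs $(r,r')$ have $\gtrsim n$ common neighbours $q$. For each such generic pair, some component of
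\[ \{(p,q,p'):(p,q)\in\Gamma_r,\ (p',q)\in\Gamma_{r'}\} \]
projects to a curve $\Psi\subset C^2$ containing $\gtrsim n$ points $(p,p')\in P_1^2$.

We claim that $\Psi$ determines $r$, and likewise $r'$, up to $O(1)$ choices. At least two lines through $r$ are tangent to $C$. Each is simply tangent at a point $q_0$ and meets $C$ transversally at another point $p_0$. Our component maps onto $\Gamma_r$, so it has a branch over $(p_0,q_0)$. The line $r'q_0$ is transversal to $C$. Hence $p'$ is a local parameter on this branch, while $p$ is ramified. So $p_0$ is one of the $O(1)$ branch points of the first projection of $\Psi$. Each of these lies on $O(1)$ tangent lines, and $r$ is the intersection of two such lines.

We have found $\gtrsim n^2$ distinct curves, each containing $\gtrsim n$ points of $P_1^2$. After a generic projection to $\C^2$, this contradicts (I2). The last assertion follows from Lemma \ref{draw}.
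\end{proof}

\subsection{Reduction modulo a valuation}
Let $k$ be a valued field, and let $x$ be injective on a triple $e$. Send its three values to $0,1,\infty$ by a M\"obius map. The preimages of the residue classes of $\PP^1(k)$ are the \emph{branches} at $e$. Triples have the same \emph{median} if they have the same branches. If the three values are finite, let $D(e)$ be the smallest closed disc containing two of them. The branches are then the open discs of the same radius inside $D(e)$, and the complement of $D(e)$.

\begin{definition}\label{approx}
An \emph{approximate drawing} consists of distinct points $(u_e,w_e)\in k^2$, $e\in H$, and slopes $x(p)\in\PP^1(k)$, injective on triples, with the following property. If $e\ne e'$ share a vertex $p$, of any colour, then the slope $(w_e-w_{e'})/(u_e-u_{e'})$ lies in the same branch at $e$ as $x(p)$.
\end{definition}

The dual of a drawing $(x,y)$ is an approximate drawing with slopes $x$.

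\begin{proposition}\label{median}
A wild sequence with approximate drawings has a large part with a common median. If coordinates are chosen so that its branches are the residue classes, then the reduction $\bar x$ is a shadow of this part.
\end{proposition}

\begin{proof}
We start with the second assertion. Given a subsystem with at least two triples, translate and dilate its points so that they are integral, with non-constant reduction. The reduced points belonging to a vertex $p$ lie on a line of slope $\bar x(p)$. These lines are not all concurrent, so their constant terms give a third solution.

Now make $x$ finite by a linear change of coordinates, and suppose that each disc equals $D(e)$ for only $o(n^2)$ triples. We may assume that $p,q$ is always a closest pair. The maximal discs $D(e)$ among those containing fewer than $\eta n$ vertices are disjoint, so they account for at most $\eta n^2$ triples. By averaging, the discs $D(e)$ of a large part have a common point, say $0$. Let $\lambda_e$ be the radius of $D(e)$. By Lemma \ref{pig}(a), only $o(n^2)$ triples have two vertices with $|x|=\lambda_e$. So, on a pruned large part and after renaming colours,
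\[ |x(p)|<|x(q)|=\lambda_e<|x(r)|. \]
Between $e$ and another triple through $p$, $q$ or $r$, the quantity $|\Delta w|$ is accordingly smaller than, equal to, or larger than $\lambda_e|\Delta u|$.

Let $q$ have degree $m$. There is a set $E_q$ of at least $m/4$ triples through $q$ such that, for distinct $e_1,e_2\in E_q$, at least $m/6$ triples $e$ through $q$ satisfy
\begin{equation}\label{far}
|u_e-u_{e_1}|=|u_e-u_{e_2}|\ge\rho:=|u_{e_1}-u_{e_2}|.
\end{equation}
Indeed, take a smallest closed disc containing $2m/3$ of the values $u_e$. Use one of its open subdiscs if that contains $m/4$ values, and the whole disc otherwise.

The sets $E_q$ give $\gtrsim n^2$ edge-disjoint triangles on the vertices. By the triangle removal lemma \cite{RS}, there are $\gtrsim n^3$ choices of $q$ and $e_0$ such that $e_0$ shares its first vertex with some $e_1\in E_q$, and its third vertex with a different $e_2\in E_q$. Put $\lambda=|x(q)|$, $U=|u_{e_0}-u_{e_2}|$ and $W=|w_{e_0}-w_{e_1}|/\lambda$. Then $W<\max(U,\rho)$ and $U<\max(W,\rho)$, so $U,W<\rho$. Therefore \eqref{far} implies
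\[ |w_e-w_{e_0}|=\lambda_e|u_e-u_{e_0}|\ne0. \]
By averaging, this holds for one $e_0$ and all $e$ in a large part. Move the point of $e_0$ to the origin.

If $e,e'$ in this part share $p$, then $|\Delta w|<\min(\lambda_e,\lambda_{e'})|\Delta u|\le\max(|w_e|,|w_{e'}|)$. So $|w_e|$ depends only on $p$. Similarly $|u_e|$ depends only on $r$. The identity $|w_e|=|x(q)||u_e|$ thus defines a homomorphism to the value group, and Lemma \ref{hom} gives a wild sequence of fibres. On a fibre, $\lambda_e$ is constant, so there is a common median. The reduced shadow is $0$ on $P_1$ and $\infty$ on $P_3$. This contradicts Lemma \ref{curve}.
\end{proof}

\section{Local limits of line arrangements}\label{s4}

Let $H$ be a wild sequence with real drawings. Dualise, so that vertices are lines in $\R^2$ and triples are points. We may assume that no line is vertical and no two are parallel. At most $O(n^2/M^2)$ points lie on $M$ or more lines. After keeping a random half of the lines and passing to a large part, we may therefore assume that each triple lies on exactly three lines. By Lemma \ref{pig}(b), we may also assume that the slopes of the three colours lie in disjoint intervals.

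Define the crossing distance $d(a,b)=\frac12\sum_\ell|\operatorname{sgn}\ell(a)-\operatorname{sgn}\ell(b)|$, where $\ell$ runs over the equations of our lines. It is additive along segments. We first note that
\begin{equation}\label{ahl}
|\{e'\in H:d(e,e')\le R\}|\lesssim R^2,\qquad e\in H,\ R\ge1.
\end{equation}
This follows by the method of Clarkson and Shor \cite{CS}. Sample the lines with probability $1/(2R)$, and consider the cell containing a generic point next to $e$. Each $e'$ in \eqref{ahl} is, with probability $\gtrsim R^{-2}$, a corner of this cell between sides of different colours. A convex polygon has at most six such corners. By \eqref{ahl} and the Vitali covering lemma, for $Y\subset H$,
\begin{equation}\label{max}
\Big|\Big\{e\in H:\sup_{R\ge1}R^{-2}|\{e'\in Y:d(e,e')\le R\}|>\lambda\Big\}\Big|\lesssim|Y|/\lambda.
\end{equation}

\subsection{Galaxies}
Take an ultraproduct, and give its triples the Loeb measure normalised by $n^2$. The inequality \eqref{max} passes to this measure. On each line, order the crossings with the other lines, breaking ties arbitrarily. Passing to the next crossing is a measure-preserving map on ordered pairs of lines. By Birkhoff's theorem, a measurable set of triples has a density along almost every orbit.

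Delete the triples on orbits of density less than $\kappa_0$, and repeat this countably many times. Each orbit is emptied at most once, so at most measure $\kappa_0$ is lost. For small $\kappa_0$, we are left with a set $H^\infty$ of positive measure, which has density at least $\kappa_0$ along all three lines of almost every one of its triples.

Join two triples of $H^\infty$ if they share a line and are at finite distance. A \emph{galaxy} $\cG$ is a connected component. It is countable, and its finite subsets are isomorphic to subsystems of members of our sequence. We write $B(e,R)$ for balls in $\cG$. The \emph{upper density} of $Y\subset\cG$ is $\limsup_R|Y\cap B(e,R)|/R^2$; it does not depend on $e$. For a set $A$ of vertices, let $\partial A$ be the set of triples with exactly two vertices in $A$, and put
\[ m_A(e,R)=R^{-2}|\{e'\in B(e,R):e'\text{ has a vertex outside }A\}|. \]

\begin{proposition}\label{gal}
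There are constants $C,\theta,\epsilon_0>0$ with $C\epsilon_0\le\theta/2$ such that almost every galaxy has the following properties, for all $e\in\cG$.
\begin{itemize}
\item[(G1)] For large $R$ we have $|B(e,R)|\sim R^2$, and all but $o(R^2)$ of these triples use only $CR$ vertices. Each vertex lies in at most $2R+1$ of them.
\item[(G2)] If $Y$ has upper density $\eta$, then the triples $e'$ with $\sup_{R\ge1}R^{-2}|Y\cap B(e',R)|>\lambda$ have upper density $O(\eta/\lambda)$.
\item[(G3)] For each $K$ in a prescribed countable family of finite measurable functions on $H^\infty$, the upper density of $\{K>t\}$ tends to $0$ as $t\to\infty$.
\item[(G4)] Let $0<\epsilon\le\epsilon_0$, let $\Sigma$ be a finite set of vertices, and let $R_1\ge R_0(e,\epsilon,\Sigma)$. Suppose that $|\partial A\cap B(e,R)|\le\epsilon R^2$ for all $R\ge R_1$, and $m_A(e,R)\le\theta$ for some $R\ge R_1$. Then $m_A(e,R)\le C\epsilon$ for all $R\ge R_1$. Moreover, each vertex of $\Sigma$ lies in two triples of $B(e,R_1)$ whose other vertices belong to $A$.
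\end{itemize}
\end{proposition}

The conclusion of (G4) at $e$ implies $m_A(e',R)\le\theta$ for every $e'\in\cG$ and all large $R$. We will use this to pass from one centre to another.

\begin{proof}
Property (G2) follows from the Vitali argument inside $\cG$, and (G3) follows from \eqref{max}.

Call a triple \emph{$R$-regular} if each of its lines continues for distance $30R$ in both directions, and every segment of length $\ge R/100$ in these stretches has at least $\kappa R$ triples of $H^\infty$ in its interior. Here $\kappa=\kappa_0/1000$. Almost every triple is $R$-regular for all large $R$. So, by (G3), the ball $B(e,10R)$ contains $o(R^2)$ irregular triples. By the maximal ergodic theorem, only $o(R)$ of them lie on any fixed line of $\cG$.

Let $\mathcal R$ be the set of lines of the regular triples in $B(e,10R)$. By \eqref{ahl}, $|\mathcal R|\lesssim R$. A line through $e$ has $\gtrsim R$ regular triples in $B(e,R/2)$, and their other lines give $|B(e,R)|\gtrsim R^2$. This proves (G1).

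For the first assertion of (G4), it suffices to show, for large $R$ and uniformly in $A$, that
\begin{equation}\label{step}
m_A(e,R)\le\theta\quad\Longrightarrow\quad m_A(e,2R)\lesssim\epsilon+o(1).
\end{equation}
Indeed, the conclusion controls all radii in $[R/2,2R]$, so it can be iterated both upwards and downwards.

Let $\mathcal E\subset\mathcal R$ consist of two kinds of lines: those outside $A$ which come within $R/2$ of $e$, and those containing $\kappa R/3$ triples of $B(e,10R)$ which are irregular or in $\partial A$. Then $|\mathcal E|\lesssim(\theta+\epsilon+o(1))R/\kappa$, so we can arrange that $|\mathcal E|<\kappa R/3$. Call the lines in $\mathcal R\setminus(A\cup\mathcal E)$ \emph{walls}. They have the following property.
\begin{itemize}
\item[(W)] A segment of a wall which starts within $9R$ of $e$, and has length $\ge R/100$, is crossed in its interior by a wall of another colour.
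\end{itemize}
Indeed, the segment contains a regular triple of $B(e,10R)$ which is outside $\partial A$ and avoids $\mathcal E$. This triple has a second line outside $A$.

We claim that no wall comes within $4R$ of $e$. Otherwise, the cell $\Omega\ni e$ of the arrangement of walls has a boundary point within $4R$ of $e$. Suppose that $a,a'\in\partial\Omega$ lie on walls of the same colour, both above $\Omega$ or both below it, and that $d(e,a)\le8R$. Go from $a$ to $a'$ along these walls, turning at their intersection if they differ. This path is a graph whose slopes lie in the interval of that colour. A wall of another colour which crossed it would separate $a$ from $a'$, which is impossible. So $d(a,a')\le R/50$ by (W).

Thus $\partial\Omega$ is the union of six closed sets, each of which has diameter $\le R/25$ or is farther than $8R$ from $e$. The component of $\partial\Omega$ through our boundary point therefore has diameter $\le6R/25$. It contains no ray, by (W), so it is a polygon surrounding $e$. Then a wall comes within $R/2$ of $e$, contrary to the definition of $\mathcal E$. This proves the claim.

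Now let $\ell\notin A$ be a line of a regular triple in $B(e,2R)$. It has $\kappa R$ triples in $B(e,3R)$. By the claim, all but $|\mathcal E|$ of them are irregular or in $\partial A$. So there are $\lesssim(\epsilon+o(1))R$ such lines, and \eqref{step} follows.

Finally, if $m_A(e,R_1)\le\theta$, then only $O(\theta R_1/\kappa)$ lines of regular triples in $B(e,R_1/2)$ lie outside $A$. Each line of $\Sigma$ has at least $\kappa R_1$ regular triples in this ball. For small $\theta$, this gives the last assertion.
\end{proof}

\subsection{Two consequences}

\begin{lemma}\label{gen}
For $R$ large in terms of $e$, the following holds. If $A$ contains the vertices of $B(e,R)$, and no vertex outside $A$ lies in two triples of $\partial A$, then $A$ contains every vertex of $\cG$.
\end{lemma}

\begin{proof}
By (G1), $|\partial A\cap B(e,R')|=o(R'^2)$ uniformly in such $A$. So (G4) gives $m_A(e,R')\le\theta$ for all $R'\ge R$. Apply (G4) again, with $\Sigma$ any single vertex.
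\end{proof}

\begin{lemma}\label{exp}
There is $\eta=\eta(\cG)>0$ with the following property. If a function on the vertices is constant on every triple outside a set $Y$ of upper density $\le\eta$, then one of its level sets $A$ satisfies $m_A(e,R)\le\theta$ for every $e$ and all large $R$.
\end{lemma}

\begin{proof}
Write $R_0=R_0(e,\epsilon_0,\emptyset)$. Let $K(e)$ be the least integer $K\ge R_0$ such that the triples of $B(e,R_0)$ are connected to each other inside $B(e,K)$. By (G1) and (G3), the set $\{K\le t\}$ has positive lower density for some $t$. If $\eta$ is small, (G2) gives $e$ in this set with $Y\cap B(e,t)=\emptyset$ and $|Y\cap B(e,R)|\le\epsilon_0R^2$ for all $R\geq 1$. The function is then constant on $B(e,R_0)$, and (G4) applies.
\end{proof}

\section{Proof of Theorem \ref{main} for lines}\label{s5}

We restate Theorem \ref{main}(a) in the terminology of Section \ref{s3}.

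\begin{thm}\label{lines}
No wild sequence has real drawings.
\end{thm}

Suppose otherwise. Among the wild sequences with real drawings, choose one which has shadows of the largest possible type $j$, over any fields of characteristic zero. By Lemma \ref{curve}, $j\in\{0,1\}$. If $j=0$, we call all vertices \emph{free}. If $j=1$, we name the constant colour $P_3$, call the vertices of $P_1\cup P_2$ free, and require all shadows below to be constant on $P_3$.

By Lemma \ref{draw}, a large part has a second drawing, in which $P_3$ is collinear if $j=1$. Fix a galaxy $\cG$ of the real drawing, as in Proposition \ref{gal}. The second drawing induces a drawing of $\cG$. We will apply (G3) to countably many functions. Each is defined by countably many conditions on distances, on membership in $H^\infty$, and on the vanishing of integer polynomials at the coordinates of the second drawing. They are therefore measurable.

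By Lemma \ref{gen}, the drawing of $\cG$ is defined over a finitely generated field $k$. Lift its points to $k^3$. Each triple then has a relation
\begin{equation}\label{rel}
\alpha p+\beta q+\gamma r=0,\qquad\alpha\beta\gamma\ne0.
\end{equation}
Let $V$ be the free $k$-vector space on the vertices, modulo these relations. By Lemma \ref{gen} it has finite dimension $d$. Since $V$ maps to $k^3$, the vertices are distinct points of $\PP(V)$, and the triples span distinct lines. Put $V_0=\operatorname{span}P_3$ if $j=1$, and $V_0=0$ if $j=0$. No free vertex lies in $V_0$.

Let $\Sigma(e)$ be the vertex set of the smallest ball around $e$ which spans $V$. We write $R(e,\epsilon)$ for a radius which is large enough for (G4), with $\Sigma(e)$ and both $\epsilon$ and $\epsilon_0$, and for the next two lemmas.

\subsection{Reduction at a single place}

\begin{lemma}\label{gap}
For every $\epsilon>0$ there is $Q$ such that the following holds for $R\ge R(e,\epsilon)$. Let $x$ be a shadow of $B(e,R)$ over a field with an absolute value such that $|m|\ge1/m$ for all integers $1\le m\le Q$. Then at most $\epsilon R^2$ triples of $B(e,R)$ have both a free vertex with $|x|\le1$ and a free vertex with $|x|\ge Q$.
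\end{lemma}

\begin{proof}
We require $R(e,\epsilon)\ge Q$, and that the exceptional set in (G1) has size $\le\epsilon R^2/2$. Suppose that no $Q$ works, and fix a large $K$. For each large $Q$, Lemma \ref{cut} gives a system of $\gtrsim K^2$ offending triples on $O(K)$ vertices. Take an ultraproduct as $Q\to\infty$. The bounded elements form a valuation ring $\cO$ of residue characteristic zero. We obtain a system $H_K$ with a shadow $x$, in which every triple has a free vertex with $x\in\cO$ and a free vertex with $x\notin\cO$.

The sequence $(H_K)$ is wild and has real drawings. By Lemma \ref{draw} and Proposition \ref{median}, a large part has a common median, and reduction at this median gives a shadow. Either $\cO$ or its complement lies in a single branch. That branch contains exactly one vertex of each triple, and this vertex is free. So, on a large part, the reduced shadow has type at least $j+1$, a contradiction.
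\end{proof}

Call a non-archimedean absolute value \emph{tame} if its residue characteristic is zero or exceeds $Q$. We may raise it to any power. So, in the tame case, Lemma \ref{gap} says that any open or closed disc separates the free vertices of at most $\epsilon R^2$ triples.

A \emph{gauge} at a non-archimedean place assigns a norm $N$, with values in the value group, to the line spanned by each vertex. We can then speak of the \emph{unit vectors} of a vertex. A triple is \emph{balanced} if $N(\alpha p)=N(\beta q)=N(\gamma r)$. In that case, each of its unit vectors is an integral combination of the other two.

A lattice $\Lambda\subset V$ over the valuation ring defines a gauge $\|\cdot\|_\Lambda$. Divide the vertices into \emph{classes} according to their reductions in the projective space of $\Lambda$, except that all vertices reducing into the reduction of $V_0$ form one class. A triple meeting three classes is balanced.

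The classes come from a shadow. Adjoin indeterminates, with the Gauss valuation. Let $f$ be the generic linear combination of a basis of $\Lambda^*$, and $f_0$ that of a basis of $\Lambda^*\cap V_0^\perp$. Then $x_\Lambda=f/f_0$ is a shadow which is injective on the free vertices. Its residue classes are our classes, and $\max(|f(p)|,|f_0(p)|)=\|p\|_\Lambda$.

We call $\Lambda$ \emph{good for $e$} if it is generated by the unit vectors of $\Sigma(e)$, and no free vertex of $B(e,R(e,\epsilon))$ shares its class with another vertex of this ball.

\begin{lemma}\label{good}
Let $\epsilon\le\epsilon_0$, let the place be tame, and let $\Lambda$ be good for some triple. Then, for every $e$ and every $R\ge R(e,\epsilon)$, each class contains a free vertex of only $O(\epsilon R^2)$ triples of $B(e,R)$, and only $O(\epsilon^{1/2}R^2)$ triples of this ball are unbalanced. In residue characteristic zero, the first bound improves to $o(R^2)$, uniformly in the place and the class.
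\end{lemma}

\begin{proof}
Let $A$ be the complement of the set of free vertices in a class. Lemma \ref{gap}, applied to $x_\Lambda$, bounds $\partial A$. The set $A$ omits at most one vertex of the ball in the definition of goodness. Apply (G4) there, and then at $e$. This gives the first bound, and the second follows from (G1) and Lemma \ref{pig}(a). In residue characteristic zero, the last application of (G4) works with arbitrarily small $\epsilon$.
\end{proof}

Fix $\epsilon$ so that $\epsilon^{1/2}$ is small compared with $\epsilon_0$ and with the constant of Lemma \ref{exp}. Write $R(e)=R(e,\epsilon)$, and fix $e_0\in\cG$.

\subsection{The configuration is algebraic}

\begin{proposition}\label{alg}
After extending scalars and choosing a basis, all vertices in $\PP(V)$ are defined over a number field.
\end{proposition}

\begin{proof}
We use induction on the transcendence degree. Extend $k$ so that it is the function field of a curve over an algebraically closed field $k_0$ of smaller transcendence degree. By Lemma \ref{gen}, it suffices to make all vertices $k_0$-rational.

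All places $v$ of $k/k_0$ are tame. Normalise them so that $\log|\cdot|_v$ takes the values $\Z$. Identify $V$ with $k^d$, let $\Lambda_v=\cO_v^d$, and let $h(p)=\sum_v\log\|p\|_v$ be the height. The lattice $\Lambda_v$ is good for $e_0$ outside a finite set $S$ of places. For $v\notin S$, we use the gauge $N_v=\|\cdot\|_v$.

\subsection*{Step 1. Gauges at the places in $S$}
For $v\in S$, we find a gauge $N_v\sim\|\cdot\|_v$ whose unbalanced triples have density zero.

Let $x=x_{\Lambda_v}$. Call a chordal disc of radius $<1$ \emph{light} if it contains at most one value of $x$ on $B(e_0,R(e_0))$. As in Lemma \ref{good}, a light disc contains free vertices of only $o(R^2)$ triples of $B(e_0,R)$. Maximal light discs are disjoint. So, by Lemma \ref{pig}(a), the triples with two vertices in one light disc have density zero. The median of any other triple is either the standard one or is given by a disc which is not light. Since $v$ is discrete, this leaves finitely many medians.

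For any two of them, $\mathbf m\ne \mathbf m'$, some branch at $\mathbf m$ and some branch at $\mathbf m'$ together cover $\PP^1$. Discard the triples with median $\mathbf m$ which have a free vertex in that branch at $\mathbf m$, and likewise for $\mathbf m'$. By Lemma \ref{gap}, they have density zero. Now all remaining triples through a free vertex $p$ have the same median $\mathbf m(p)$.

For each median, fix a norm on the space of pairs $(f,f_0)$ whose residue classes are its branches, and for which $(1,0)$ has norm one. Let $N_v(p)$ be the norm of $(f(p),f_0(p))$ belonging to $\mathbf m(p)$. For all other vertices, let $N_v=\|\cdot\|_v$. The remaining triples are then balanced.

\subsection*{Step 2. Triples are nearly balanced}
For a triple $e$, put $h(e)=1+\max(h(p),h(q),h(r))$, and define the non-negative integer
\[ \operatorname{cost}(e)=\sum_v\log\frac{\max(N_v(\alpha p),N_v(\beta q),N_v(\gamma r))}{\min(N_v(\alpha p),N_v(\beta q),N_v(\gamma r))}. \]
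We claim that, for every $\delta>0$,
\begin{equation}\label{cost}
\operatorname{cost}(e)\le\delta h(e)\quad\text{outside a set of density zero.}
\end{equation}

For $v\notin S$ and an integer $s\ge1$, call a congruence class of $\PP^{d-1}(k)$ modulo $\mathfrak m_v^s$ a \emph{cluster}. Clusters are counted separately for different $(v,s)$. Let $\lambda(p,q)$ count the clusters containing both $p$ and $q$; then $\lambda(p,q)\le h(p)+h(q)$ for $p\ne q$. The three norms in the definition of the cost are proportional to the three $v$-adic chordal distances. So the cost outside $S$ is at most the sum of $\lambda$ over the three pairs. By the product formula, if $F$ is a form with $F(q)\ne0$, then
\begin{equation}\label{prod}
|\{\text{clusters containing $q$ and a zero of $F$}\}|\le h(F)+h(q)\deg F.
\end{equation}

If \eqref{cost} fails, we find a wild sequence inside balls $B(e_0,L)$, with $n\sim L$, on which $\lambda(p,q)\gtrsim h(e)$. In this step, $p,q$ denote the vertices of two fixed colours, with $p$ free. The intersection of two lines has height at most the sum of the heights of four points spanning them. So, for all but $O(L)$ triples, two vertices have $1+h\sim h(e)$. By Lemma \ref{pig}(a), we may assume that $h(e)\sim h_L$ for a single number $h_L$. Prune. By Lemma \ref{good}, every cluster then contains $o(L)$ of the vertices $p$.

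Choose a linear map $\pi:k^d\to k^3$, with coefficients in $k_0$, which gives a drawing of our finite system. Fix a large $M$, and sample $p_1,\dots,p_M$ independently. There is a non-zero ternary form $F$ of degree $O(\sqrt M)$ and height $O(\sqrt Mh_L)$ vanishing at all $\pi(p_i)$. This is Siegel's lemma: it follows from Riemann-Roch on taking at least $2M$ monomials.

For each $q$, consider the number of clusters containing $q$ and some $p_i$. It is $O(Mh_L)$. Its mean is $\gtrsim Mh_L$, because clusters have probability $o(1)$. So for some sample it is $\gtrsim Mh_L$ for $\gtrsim L$ vertices $q$, with constants independent of $M$. For large $M$, \eqref{prod} forces $F(\pi q)=0$ for these $q$. Pass to a large part on which $\pi q$ lies on a single irreducible component $\Gamma$ of $F=0$. This component has many $k$-points, so it is defined over $k$, and its height is $O(h_L)$.

For a cluster $Z$, let $a_Z$ count its vertices $p$ with $\pi p\notin\Gamma$, and let $b_Z$ count its vertices $q$. We sum only over clusters with $b_Z\ge1$. Then
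\[ a_Z=o(L),\qquad\sum a_Z\lesssim Lh_L,\qquad\sum b_Z(b_Z-1)\lesssim L^2h_L, \]
where the middle bound is \eqref{prod}. Cauchy-Schwarz gives $\sum a_Zb_Z=o(L^2h_L)$. Hence only $o(L^2)$ of our triples have $\pi p\notin\Gamma$. This contradicts Lemma \ref{curve}, and proves \eqref{cost}.

\subsection*{Step 3. A piece of cost zero}
For every $e$, there is a finite connected set $B_e\supset B(e,R(e))$ of triples whose relations \eqref{rel} generate all linear relations among the vertices of $B(e,R(e))$. We may assume that $R(e)$ is large enough for Lemma \ref{gen}. By (G3), there is $t$ such that $B_e$ can be taken inside $B(e,t)$ for a set of $e$ of positive lower density. Constants below may depend on $t$, but not on $\delta$.

By (G2), we can choose $e$ in this set with two further properties. First, \eqref{cost} holds throughout $B_e$. Second, for each $v\in S$, at most $\epsilon_0R^2$ triples of $B(e,R)$ are unbalanced, for every $R\geq 1$.

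Let $\Lambda'_v$ be the lattice generated by the $N_v$-unit vectors of $B(e,R(e))$. Let $A$ be the set of vertices whose unit vectors lie in $\Lambda'_v$. All triples of $\partial A$ are unbalanced. So we can apply (G4) at $e$ and then at $e_0$, using Lemma \ref{good} for $v\notin S$ and Step 1 for $v\in S$. It shows that each vertex of $\Sigma(e_0)$ lies in a triple of $B(e_0,R_1)$ whose other vertices are in $A$. For $v\notin S$ we can take $R_1=R(e_0)$. That triple is then balanced, so $\Lambda_v'\supset\Lambda_v$. For $v\in S$, the radius $R_1$ does not depend on $e$, so $\Lambda'_v$ contains a fixed multiple of $\Lambda_v$.

Let $g$ be the total cost of $B_e$. Rescale its vectors and relations so that the coefficients equal $1$ along a spanning tree of the vertex-triple incidence graph. Then $\sum_v|\log(N_v(p)/N_v(p'))|\lesssim g$ for any two of its vertices, and all its coefficients have height $O(g)$. Choose a basis $p_1,\dots,p_d$ among the vertices of $B(e,R(e))$. By Cramer's rule, the coordinates of the other vertices of this ball have height $O(g)$. The inclusions above therefore give
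\[ \log|\det(p_1,\dots,p_d)|_v\ge d\log N_v(p_1)-E_v,\qquad\sum_vE_v\lesssim g+1. \]
Summing over $v$ yields $h(p_1)\lesssim g+1$, and hence $h(e')\lesssim g+1$ for all $e'\in B_e$. Now \eqref{cost} gives $g\lesssim\delta(g+1)$. For small $\delta$, it follows that $g=0$.

The coefficients on $B_e$ thus lie in $k_0$. So the vertices of $B(e,R(e))$ are $k_0$-rational in the basis $p_1,\dots,p_d$. By Lemma \ref{gen}, all vertices are.
\end{proof}

\subsection{The number field case}

\begin{proof}[Proof of Theorem \ref{lines}]
We may now assume that $V=k^d$, where $k$ is a number field.

\subsection*{Step 1. Almost all places}
Let $\ell(e)$ be the least integer such that, at every place of $\overline\Q$ of residue characteristic $>\ell(e)$, some lattice is good for $e$. By Proposition \ref{alg}, this function is finite almost everywhere. By (G3), some set $Y=\{\ell\le t\}$ has positive lower density. Let $S$ be a finite set of places of $k$ containing the archimedean places, those of residue characteristic $\le\max(t,Q)$, and those at which $\cO_v^d$ is not good for $e_0$. Enlarge $S$ so that the ring $\cO_S$ of $S$-integers is principal.

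Let $e\in Y$ and $v\notin S$, and extend $v$ to $\overline\Q$. Let $\Lambda$ be the standard lattice, and let $\Lambda'$ be good for $e$. The ratio $\|\cdot\|_{\Lambda'}/\|\cdot\|_\Lambda$ is constant on each triple which is balanced for both lattices. By Lemmas \ref{good} and \ref{exp}, one of its level sets $A$ satisfies the hypotheses of (G4) at $e_0$ and at $e$. Rescale $\Lambda'$ so that the ratio is $1$ on $A$.

By (G4), each vertex of $\Sigma(e_0)$ lies in a $\Lambda$-balanced triple whose other vertices are in $A$. So $\Lambda\subset\Lambda'$. Symmetrically, $\Lambda'\subset\Lambda$. In particular, $e$ is balanced for $\Lambda$.

Represent the vertices by primitive vectors in $\cO_S^d$. We have shown that the ratios of the coefficients in \eqref{rel} are $S$-units for all $e\in Y$.

\subsection*{Step 2. The remaining places}
Take a wild sequence inside $Y\cap B(e_0,L)$, with $n\sim L$. Choose $k$-rational linear forms $f,f_0$, with $f_0$ vanishing on $V_0$, such that $x=f/f_0$ is a shadow which is finite and injective on the free vertices. Fix $v\in S$. We claim that, on a large part and after an affine change of $x$ over $k_v$, the three values of each triple are at mutual chordal distances $\gtrsim1$.

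Prune so that all degrees are at least $\kappa L$. Normalise a smallest disc containing $\kappa L/4$ free values to be the unit disc. Each free vertex in it has fewer than $\kappa L/4$ free values within distance $1/2$. So, on a large part, one free vertex lies in the unit disc, and the other free vertices are at distance $>1/2$ from it. By Lemma \ref{gap}, all free values are bounded on a further large part. If $j=1$, this proves the claim.

If $j=0$, we must also exclude that the other two values are within $o(1)$ of each other on a large part. In that case, apply Lemma \ref{pig}(a) to a randomly shifted grid in $k_v$, whose mesh tends to zero slowly. On a large part, both values are then within $o(1)$ of a single point, while the third value is not. This contradicts Lemma \ref{gap}.

Applying the claim successively for all $v\in S$, we obtain a large part and norms $N_v$ on the lines spanned by its vertices such that
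\[ |\alpha|_vN_v(p)\sim|\beta|_vN_v(q)\sim|\gamma|_vN_v(r),\qquad v\in S. \]
By Dirichlet's unit theorem, we can multiply each vector $p$ by an $S$-unit so that $N_v(p)\sim\nu(p)$, where $\nu(p)$ does not depend on $v\in S$. Then $|\alpha/\beta|_v\sim\nu(q)/\nu(p)$ for all $v\in S$. Since $\alpha/\beta$ is an $S$-unit, the product formula gives $|\alpha/\beta|_v\sim1$. So $\alpha/\beta$ has bounded height, and likewise $\beta/\gamma$.

By Northcott's theorem, $(\alpha:\beta:\gamma)$ is constant on a large part. Then $p\mapsto\alpha p$, $q\mapsto\beta q$, $r\mapsto\gamma r$ is a homomorphism to $k^d$ which is injective on each colour. This contradicts Lemma \ref{hom}.
\end{proof}

\section{Proof of Theorem \ref{main} for curves}\label{s6}

Let ${}^*\R$ be an ultrapower of $\R$, valued by its ring of bounded elements. Its residue field is $\R$. By Proposition \ref{median}, Lemma \ref{draw} and Theorem \ref{lines},
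\begin{equation}\label{goal}
\text{no wild sequence has approximate drawings over ${}^*\R$.}
\end{equation}
In this section, $|\cdot|$ is the ordinary absolute value, and $a\ll b$ means that $a/b$ is infinitesimal.

\subsection{Case (b)}
Suppose that we have a wild sequence of curves as in (b). Fix a large $K$, and cut each curve into $O(n/K)$ smooth arcs along which the tangent turns by $O(K/n)$. Apply Lemma \ref{cut}, and take an ultraproduct as $n\to\infty$. We get a finite system $H_K$ with marked points in ${}^*\R^2$. All secants of an arc are infinitesimally close to one direction, and the three directions in a triple make angles $\gtrsim1$. This is an approximate drawing. The sequence $(H_K)$ contradicts \eqref{goal}.

\subsection{Case (c)}
Here the additional difficulty comes from nearly tangent circles. Suppose that we have a wild sequence of unit circles. Pass to a large part in which, for each colour, the radii to the marked points have directions in a fixed short arc. Rotate so that these arcs avoid the horizontal directions. By Lemma \ref{pig}(a), applied to a randomly shifted grid, we may assume that the abscissae $u_e$ of all marked points lie in one short interval $I$.

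Put $g(u)=\sqrt{1-u^2}$. After reflecting and renaming colours, the relevant arcs of colours $2$ and $3$ are convex graphs $f(u)=b-g(u-a)$. Those of colour $1$ are either all convex, or all concave graphs $f(u)=b+g(u-a)$. Here $u-a$ stays in a compact subinterval of $(-1,1)$ for $u$ near $I$.

Let $\sigma(u,a)=-g'(u-a)$ be the slope of a convex arc. The slope of $p$ at $u$ is $\sigma(u,t_p(u))$, where $t_p(u)=a_p$ in the convex case and $t_p(u)=2u-a_p$ in the concave case. Fix $K$. Let $\ell(e)$ be the length of the interval spanned by $u_e$ and the abscissae of the $K$ neighbouring marked points on either side along $p$.

\begin{lemma}\label{tangent}
Let $P_1$ be concave, and put $\vartheta(e)=|t_p(u_e)-a_q|$. For fixed $K$ and $C$, only $o(n^2)$ triples satisfy
\[ \vartheta(e)\le C\min(\ell(e),|a_q-a_r|). \]
The same holds with $q$ and $r$ exchanged.
\end{lemma}

\begin{proof}
Suppose that these triples form a large part. Since $\sum_e\ell(e)\lesssim n$, we may assume that $\vartheta=o(1)$. Keep the triples whose interval is longer on one fixed side, say the right, and of these keep every $K$-th along each $p$. Then
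\begin{equation}\label{space}
u_{e'}-u_e\gtrsim\vartheta(e)\quad\text{whenever $e'$ lies to the right of $e$ on the same $p$.}
\end{equation}
We will use the following observation twice.
\begin{itemize}
\item[($*$)] Suppose that each marked point $e$ of a large part lies within vertical distance $O(\rho(e)^2)$ of a fixed concave arc $f_*$. Then, for some $z$, a large part satisfies $|u_e-z|\lesssim\rho(e)$.
\end{itemize}
Indeed, $(f_*-f_q)''\le-2$. So $u_e$ is within $O(\rho(e))$ of a zero or a critical point of $f_*-f_q$, or of an endpoint of $I$. The same holds for $r$. Choose one of these points at random for every $q$ and $r$, and apply Lemma \ref{pig}(b).

\emph{Step 1. On a large part, there are numbers $z_p$ with $|u_e-z_p|\lesssim\vartheta(e)$.} By averaging, we can fix $p_*$ and keep only those $e=(p,q,r)$ for which $q$ lies in a triple $e_*$ through $p_*$ with $\vartheta(e_*)\le\vartheta(e)$. The function $f_p-f_q$ is largest at $(a_p+a_q)/2=u_e+O(\vartheta(e))$, where its value is
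\[ b_p-b_q+2g\big((a_p-a_q)/2\big)=O(\vartheta(e)^2). \]
Let $e'=(p,q',r')$ minimise $\vartheta$ among the remaining triples through $p$. Take the mixed difference of the last expression over $\{p,p_*\}\times\{q,q'\}$. Since $g''\le-1$, we get
\[ |a_p-a_{p_*}|\,|a_q-a_{q'}|\lesssim\vartheta(e)^2. \]
If $|a_q-a_{q'}|\lesssim\vartheta(e)$ on a large part, take $z_p=(a_p+a_{q'})/2$. Otherwise $|a_p-a_{p_*}|\lesssim\vartheta(e)$ on a large part. Then $|f_{p_*}(u_e)-f_q(u_e)|\lesssim\vartheta(e)^2$, and ($*$) applies.

\emph{Step 2. The contradiction.} Keep the triples on one fixed side of $z_p$, omit the innermost one on each $p$, and prune. Put $s(e)=|u_e-z_p|$. By \eqref{space} and Step 1, the values of $s$ grow at least geometrically along each $p$. Moreover, $\vartheta(e)\lesssim s(e')$ whenever $s(e')>s(e)$ on the same $p$.

Take distinct triples $e_0=(p,q_0,r_0)$ and $e_1=(p,q_1,r_1)$ from the inner half of those through $p$, with $\vartheta(e_0)\le\vartheta(e_1)=:d_p$. Since $|a_{q_1}-a_{r_1}|\gtrsim d_p$, some $\gamma\in\{q_1,r_1\}$ satisfies $|a_\gamma-a_{q_0}|\gtrsim d_p$. Each $p$ yields $\gtrsim n^2$ pairs $(q_0,\gamma)$, so one pair serves $\gtrsim n$ vertices $p$. Among these, let $p_*$ now be one with the smallest $d_p$.

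Within distance $O(d_p)$ of $z_p$, the function $f_p-f_{q_0}$ is $O(d_p^2)$ and has derivative $O(d_p)$. In particular, $(f_\gamma-f_{q_0})(u_{e_1})=O(d_p^2)$. The same holds at the corresponding point for $p_*$. Since $|(f_\gamma-f_{q_0})'|\gtrsim d_p$ on $I$, it follows that $|z_p-z_{p_*}|\lesssim d_p$.

Consequently $f_p-f_{p_*}$ is $O(d_p^2)$ at $z_p$, with derivative $O(d_p)$. The size of this derivative is comparable to $|a_p-a_{p_*}|$ throughout $I$. For $e$ in the outer quarter of the triples through $p$, we have $d_p=o(s(e))$, and therefore
\[ |f_p(u_e)-f_{p_*}(u_e)|\lesssim d_ps(e)=o(s(e)^2). \]
By ($*$), a large part satisfies $s(e)=(1+o(1))|z-z_p|$. By geometric growth, this allows only $O(1)$ triples through each $p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Cut each arc into $O(n/K)$ pieces, each of length $O(K/n)$ and with at most $K$ marked points. Discard the triples of Lemma \ref{tangent}, letting $C\to\infty$ slowly. Apply Lemma \ref{cut}, and take an ultraproduct as $n\to\infty$. We get a system $H_K$ of circles over ${}^*\R$, with all $u_e$ infinitesimally close to one $u_0$.

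Put $\vartheta_0(e)=\min(|t_p(u_e)-a_q|,|t_p(u_e)-a_r|)$. On a large part of the wild sequence $(H_K)$, one of the following holds for all triples:
\begin{itemize}
\item[(1)] the variation of $t_p$ over the marked points of $p$ is $\ll\vartheta_0(e)$;
\item[(2)] $|a_q-a_r|\ll\vartheta_0(e)$.
\end{itemize}
In case (1), give $p$ the parameter $t_p(u_e)$ at one of its marked points, and give $q,r$ the parameters $a_q,a_r$. By Lemma \ref{pig}(b), we may assume that a fixed $a_0$ lies between the two closest parameters of each triple. In case (2), we may assume that a fixed $a_0$ lies between $a_q$ and $a_r$, and that $t_p(u_e)-a_0$ has a fixed sign.

In both cases, change coordinates by $(u,y)\mapsto(u,y+g(u-a_0))$. The slope $\sigma(u,a)$ becomes
\[ \sigma(u,a)-\sigma(u,a_0)=(a-a_0)\mu(u,a), \]
where $\mu$ has constant sign, $|\mu|\sim1$, and the derivatives of $\mu$ are bounded. To a vertex with parameter $a$, assign the slope $x=(a-a_0)\mu(u_0,a)$. In case (2), put $x(p)=\infty$.

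The map $a\mapsto x$ is bi-Lipschitz, so it respects branches, and $0$ lies in the disc spanned by the two closest slopes of each triple. Multiplying a slope by a factor infinitesimally close to $1$ therefore keeps it in its branch. By the mean value theorem, Definition \ref{approx} holds for $q$ and $r$, and also for $p$ in case (1).

In case (2), a secant of $p$ starting at $e$ has slope equal to an average of $(t_p(u)-a_0)\mu(u,t_p(u))$. The function $t_p-a_0$ is affine and has the same sign at both ends. So this slope has size $\gtrsim|t_p(u_e)-a_0|\gg|a_q-a_r|$, and it lies in the branch of $\infty$. In both cases we have approximate drawings, contrary to \eqref{goal}.
\end{proof}

\section{Proof of Proposition \ref{nogrid}}\label{s7}

Identify $\R^2$ with $\C$, and use the coordinates $z$ and $w=\bar z$. We identify a circle with its centre $p=(z_p,w_p)$. Its equation is $(z-z_p)(w-w_p)=1$.

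We need Hrushovski's group configuration theorem for algebraically closed fields; see \cite[Chapter 5]{Pi} or \cite[Section 3]{BB}. Consider six tuples of the same finite transcendence degree over an algebraically closed field $k$, indexed by the edges of $K_4$. Suppose that in each triangle any tuple is algebraic over the other two, and that any three tuples not forming a triangle are independent. Then, after extending $k$ by independent parameters, there is a connected algebraic group $G$ over $k$ such that a given triangle is interalgebraic, term by term, with $\alpha,\beta,\alpha\beta$ for independent generic $\alpha,\beta\in G$.

\begin{proof}[Proof of Proposition \ref{nogrid}]
Suppose that there are grids of all sizes, and take an ultraproduct. We get distinct circles $p_i,q_j,r_{i+j}$, concurrent at distinct points, for $|i|,|j|\le N$ with $N$ infinite.

\subsection*{Step 1. Finding a group}
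For $|i|\le N/2$, put $\mathbf p(i)=(p_{i+m})_{m\in\Z}$, and define $\mathbf q(i),\mathbf r(i)$ similarly. A circle is determined by three of its points. So each of $\mathbf p(i),\mathbf q(j),\mathbf r(i+j)$ is algebraic over the other two.

Let $k\subset{}^*\C$ be a countable, algebraically closed, conjugation-invariant field containing the coordinates of $\mathbf p(0)$ and $\mathbf q(0)$. Over $k$, the sequences $\mathbf p(i),\mathbf q(i),\mathbf r(i)$ are interalgebraic. They are algebraic over $p_i,p_{i+1},p_{i+2}$, so their transcendence degree is at most $6$. Choose $k$ to minimise the Loeb mean of this degree. Then, for every countable $k'\supset k$, almost every $\mathbf p(i)$ is independent of $k'$ over $k$.

Take $i,j,l$ at random with $|i|,|j|,|l|\le N/10$. By Fubini's theorem for Loeb measures, the sequences $\mathbf p$ at the six indices
\[ i,\quad j,\quad i+j,\quad l,\quad l+i,\quad l+i+j \]
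almost surely form a group configuration; we replace them by interalgebraic finite tuples. Write $p=p_i$, $q=q_j$, $r=r_{i+j}$, and let $o$ be their common point. Almost surely none of $p,q,r,o$ lies in $k^2$. As $w=\bar z$, both coordinates of each are then transcendental.

Let $U_1,U_2,U_3$ be the loci of $p,q,r$ over $k$. They are invariant under $(z,w)\mapsto(\bar w,\bar z)$. In particular,
\begin{equation}\label{sym}
\text{if $U_i$ is a curve, then $z$ and $w$ have the same degree on it.}
\end{equation}
Extend $k$ as in the group configuration theorem; this does not change the loci. Now $p,q,r$ are algebraic over $\alpha$, $\beta$ and $\gamma=\alpha\beta$, respectively.

Suppose that $U_1=U_2=U_3$ is a curve on which $z$ has degree one. By \eqref{sym} it is a line or a circle. It contains $p,q,r$, so it is the unit circle around $o$, and $o$ is algebraic over the original field $k$. This was excluded. So, after permuting the colours, we may assume that $U_1$ and $U_2$ are not one and the same curve on which $z$ has degree one.

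\subsection*{Step 2. Degenerating the triple}
Let $X_1,X_2$ be the loci of $(\alpha,p)$ and $(\beta,q)$. By the last assumption, their function fields have an independent amalgam over $z_p=z_q$ in which $w_p\ne w_q$. This defines a divisor $\Delta\subset X_1\times X_2$ which dominates both factors. At its generic point $(\alpha_0,p_0,\beta_0,q_0)$, the map $X_1\times X_2\to G\times G$ is \'etale, and $z_p-z_q$ is a uniformiser.

Let $(z_m,w_m)=(p+q)/2$ and $(\delta,\eta)=(p-q)/2$. The common points of the circles $p$ and $q$ are given by
\begin{equation}\label{o}
w_o=w_m+W,\qquad z_o=z_m+\frac{W}{W^2-\eta^2},\qquad W^2=\eta^2-\frac\eta\delta.
\end{equation}
Thus $W^2$ has a simple pole along $\Delta$, and $o$ is ramified there. Since $o$ is the circumcentre of $p,q,r$, it is a rational function of them. So $r$ is ramified too. As $r$ is algebraic over $\gamma$, the element $\gamma_0=\alpha_0\beta_0$ is not generic in $G$.

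By counting dimensions, $\gamma_0$ is generic on a hypersurface of $G$, and each of $\alpha_0,\beta_0$ is generic over $k'=\overline{k(\gamma_0)}$. Hence $p_0$ and $q_0$ are generic points of $U_1$ and $U_2$ over $k'$.

Choose $X\in\operatorname{Lie}(G)(k)$ so that the formal arc $\exp(sX)\gamma_0$ is transversal to this hypersurface. Consider the arc
\[ \alpha=\exp(sX)\alpha_0,\qquad\beta=\alpha_0^{-1}\exp(sX)\gamma_0,\qquad\gamma=\exp(2sX)\gamma_0. \]
It is transversal to $\Delta$, so it embeds $\overline{k(X_1\times X_2)}$ in a field of Puiseux series in $s$. Let $\partial$ be the derivation of $\overline{k'(\alpha_0)}$ over $k'$ given by the right-invariant vector field $X$. Along the arc,
\[ p=e^{s\partial}p_0,\qquad q=e^{-s\partial}q_0, \]
while $z_r$ and $w_r$ are Puiseux series with coefficients in $k'$.

\subsection*{Step 3. Expanding the equation of the third circle}
Write $p_0=(f,A+B)$ and $q_0=(f,A-B)$. Then $B\ne0$, and $\partial f\ne0$ by transversality. We have
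\begin{align*}
z_m&=f+O(s^2),&w_m&=A+s\,\partial B+O(s^2),\\
\delta&=s\,\partial f+O(s^3),&\eta&=B+s\,\partial A+O(s^2).
\end{align*}
The equation of $r$ reads
\begin{equation}\label{third}
w_o-w_r=\omega,\qquad\text{where }\omega=(z_o-z_r)^{-1}.
\end{equation}
The constant term of $z_o$ is $f\notin k'$, so $\omega$ has no pole. The leading coefficient of $W$ therefore lies in $k'$, that is, $\kappa:=B/\partial f\in k'$.

Put $s=-\kappa t^2$. Let a dot denote the derivation $\partial/(\partial f)$, acting on coefficients, and put $E=B^2-\dot A$. For a suitable sign of $t$, \eqref{o} gives
\begin{equation}\label{expn}
w_o=t^{-1}+A+\tfrac12Et-B\dot Bt^2+O(t^3),\qquad z_o=f+t+O(t^3).
\end{equation}
Differentiating \eqref{third} gives $\dot w_o=\dot\omega=-\omega^2\dot z_o$.

Suppose first that $z_r$ has a pole. Then $\omega$ has positive order, so $A\in k'$, $E=B^2$, and $-\omega^2=\frac12\dot Et+O(t^2)$. If $\dot E\ne0$, then $\omega$ has order $1/2$. Differentiating once more would give $2\omega^3=\frac12\ddot Et+O(t^2)$, which is impossible. So $\omega$ has order at least $1$, and $\omega=-1/z_r+O(t^2)$. Now \eqref{third} shows that $E\in k'$. Thus $A+B\in k'$, although $w$ is not constant on $U_1$.

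So $z_r$ has no pole. Since $\omega^2=-\dot w_o/\dot z_o$ is then an invertible power series in $t$, the series $z_r$ is a power series in $t$ too. After a translation of the plane defined over $k'$, we can write $z_o-z_r=f+at-bt^2+O(t^3)$ with $a,b\in k'$. Comparing coefficients in \eqref{third} and \eqref{expn}, we find $c_0,c_1,c_2\in k'$ such that
\[ A=\frac1f+c_0,\qquad\frac E2=-\frac a{f^2}+c_1,\qquad-B\dot B=\frac{a^2}{f^3}+\frac b{f^2}+c_2. \]
The first two equations give $B^2=-(2a+1)f^{-2}+2c_1$. The third then gives $(a+1)^2=0$. After a further translation, we have $c_0=0$, and so
\[ p_0=(f,f^{-1}+B),\qquad q_0=(f,f^{-1}-B),\qquad B^2=f^{-2}+2c_1. \]
If $c_1=0$, then $w$ is constant on $U_1$ or on $U_2$, which is impossible. If $c_1\ne0$, then $U_1$ is a translate of the curve
\[ z=\frac{2w}{w^2-2c_1}, \]
which is the curve of Remark \ref{hyp} up to scaling. On it, $z$ has degree two and $w$ has degree one. This contradicts \eqref{sym}.
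\end{proof}

\end{document}
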